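\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{que}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\mrm}[1]{\mathrm{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mfrak}[1]{\mathfrak{#1}}
\newcommand{\bdot}{{\textstyle \cdot}}
\newcommand{\rmitem}[1]{\item[\textup{(#1)}]}
\renewcommand{\k}{\Bbbk}
\newcommand{\E}{\mcal{E}}
\newcommand{\R}{\mbb{R}}
\newcommand{\Z}{\mbb{Z}}

\begin{document}

\title{The Failure of the Moving Lemma on Smooth Complete Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety of dimension $n$ over an algebraically closed field. If $X$ is quasi-projective then, by Chow's moving lemma, any two cycle classes have representatives that meet properly. We prove that this is false for smooth complete varieties, in every characteristic and for cycles of all dimensions between $2$ and $n-2$, even though both cycles are allowed to move. It remains false for rational coefficients and numerical equivalence.

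The examples are fibered over $\mbb{P}^1$. Any two surfaces in them that dominate the base have a curve in common, however large $n$ is, and all such surfaces are singular. We deduce that the smoothing theorems of Hironaka, Kleiman and Koll\'ar--Voisin do not extend to complete varieties. We also deduce that the de Rham cap product, which Yekutieli obtained from an action of adeles on algebraic currents, cannot in general be computed by putting currents in general position.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth variety of dimension $n$ over an algebraically closed field $\k$. (Varieties are integral, separated and of finite type, and subvarieties are closed.) There are two ways to multiply homology classes on $X$ at the level of representatives.

The classical way is {\em general position}. Two cycles, of dimensions $d$ and $d'$, {\em meet properly} if their supports intersect in dimension at most $d + d' - n$; when this number is negative the supports must be disjoint. Chow's moving lemma (\cite{Ch}, \cite{Ro}) says that on a quasi-projective $X$ this can be arranged by changing one of the cycles within its rational equivalence class. There are versions for families of cycles \cite{FL} and for cohomology classes with supports \cite{Sc}. They all depend on a projective embedding.

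The other way is to let a ring of cochains {\em act}. In \cite{Ye} Yekutieli proved that the de Rham--residue complex
$\mcal{F}^{\bdot}_X = \mcal{H}om_{\mcal{O}_X}(\Omega^{\bdot}_{X/\k}, \mcal{K}^{\bdot}_X)$,
where $\mcal{K}^{\bdot}_X$ is the residue complex, is a DG module over the algebra $\mcal{A}^{\bdot}_X$ of adelic forms. The sections of $\mcal{F}^{\bdot}_X$ play the role of currents, and in characteristic $0$ the action gives the cap product. No projectivity is needed. The same is true of the product of Fulton and MacPherson \cite{Fu}, and of Gorchinskiy's adelic product on Chow groups \cite{Go}.

Could general position do the job on every smooth variety? It is well known that one cannot always keep one of the cycles fixed. Hironaka's complete threefold (\cite{Hi1}; \cite{Ha2} Appendix B) contains curves $C, C'$ whose sum is numerically trivial. A divisor meeting both curves properly has degree $0$ on each, so a divisor of nonzero degree on $C$ cannot be moved to meet $C + C'$ properly. But in order to compute a product we are free to move both factors. The statement that matters is therefore:

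\medskip \noindent
$(\mrm{M}_{d,d'})$ \ {\em Any two classes in $\opn{CH}_d(X)$ and $\opn{CH}_{d'}(X)$ have representatives that meet properly.}

\medskip \noindent
The example above does not contradict this, and as far as we know the statement has not been decided before. We show that it is false, as a consequence of the next theorem. Given a morphism $f : X \to \mbb{P}^1$, call a subvariety {\em horizontal} if it dominates $\mbb{P}^1$.

\begin{thm} \label{thm0.1}
Let $n \geq 3$ and $r, \mu \geq 1$ be integers. There is a smooth complete variety $X$ of dimension $n$ over $\k$, and a morphism $f : X \to \mbb{P}^1$ whose generic fiber is an abelian variety, with the following property. Suppose $d \geq 2$, and $Z_1, \ldots, Z_r$ are any horizontal subvarieties of dimension at least $d$. Then:
\begin{enumerate}
\rmitem{1} $\dim (Z_1 \cap \cdots \cap Z_r) \geq d - 1$.
\rmitem{2} There is a closed point $p \in X$ such that every $Z_i$ contains the subscheme $\opn{Spec} \mcal{O}_{X,p} / \mfrak{m}_p^{\mu + 1}$.
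\end{enumerate}
\end{thm}

Part (1) is as strong as it could be, since distinct subvarieties of dimension $d$ cannot meet in dimension $d$. A more detailed version is Theorem \ref{thm3.1}.

For the rest of the introduction $X$ is as in Theorem \ref{thm0.1}, with $r \geq 2$, and $H$ is a divisor class on $X$ that is ample on the generic fiber.

\begin{thm} \label{thm0.2}
\begin{enumerate}
\rmitem{1} Let $2 \leq d, d' \leq n - 2$. Two cycles on $X$ with rational coefficients, numerically equivalent to nonzero multiples of $H^{n-d}$ and $H^{n-d'}$, never meet properly. In particular $(\mrm{M}_{d,d'})$ fails on $X$.
\rmitem{2} Assume $\opn{char} \k = 0$ and $d + d' \geq n$. Then $(\mrm{M}_{d,d'})$ holds on all smooth complete varieties of dimension $n$ if and only if $\max(d, d') \geq n - 1$.
\end{enumerate}
\end{thm}

So in characteristic $0$ the question is answered in the whole range where an intersection product can be nonzero. The first failure is for two surfaces in a fourfold. We do not treat $1$-cycles outside this range.

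On a smooth projective variety in characteristic $0$, the group $\opn{CH}_d$ is generated by smooth subvarieties when $2d < n$. This was proved by Hironaka \cite{Hi2} for $d \leq 3$, by Kleiman \cite{Kl} with rational coefficients, and by Koll\'ar and Voisin \cite{KV} in general. The same holds for divisors by Bertini's theorem. None of these results extends to complete varieties:

\begin{cor} \label{cor0.1}
For $2 \leq d \leq n - 1$, the class $H^{n-d}$ is not numerically equivalent to a rational combination of smooth subvarieties of $X$.
\end{cor}

One might hope to recover general position by allowing arbitrary currents in place of cycles. This fails too. Recall that in characteristic $0$ a cocycle in $\Gamma(X, \mcal{F}^{-i}_X)$ has a class in $\mrm{H}^{\mrm{DR}}_i(X) = \mrm{H}_{\mrm{DR}}^{2n - i}(X)$.

\begin{cor} \label{cor0.2}
Assume $\opn{char} \k = 0$ and $d \geq 2$. Take $r$ homogeneous cocycles in $\Gamma(X, \mcal{F}^{\bdot}_X)$ of degrees at most $-(2d - 1)$, each of whose classes restricts nontrivially to infinitely many smooth fibers of $f$. Then their supports have a common subvariety of dimension $d - 1$.
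\end{cor}

The variety $X$ is easy to describe, and adeles are not used in its construction. We resolve the $(n-1)$-st fiber power of an elliptic surface, remove the singular fibers, and glue them back using various elements of $\opn{GL}_{n-1}(\Z)$. Gluing projective pieces that do not match is Hironaka's idea; see \cite{FP} for other threefolds that are far from projective. Here the matrices are chosen very close to singular ones. Their effect is that, near a suitable fiber, a horizontal surface traces a long and almost straight line of irrational slope in a real torus. Such a line cannot avoid a given wall, and crossing the wall forces the surface to contain a given curve.

Section 1 sets up the fiber power, following the toroidal picture of \cite{Mu} and \cite{KKMS}. Section 2 contains the estimate just described. It combines the harmonicity of tropical curves (cf.\ \cite{Gu}, \cite{BPR}) with a discrete form of the classical length--area method. Theorem \ref{thm0.1} is proved in Section 3, and the other results in Section 4.


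\section{Fiber Powers of an Elliptic Surface}

We first recall some facts on elliptic surfaces. Choose $N \in \{3, 4\}$ invertible in $\k$. Let $\E \to B_0$ be the universal generalized elliptic curve over a component of the modular curve of full level $N$ (see \cite{DR}). Then $B_0 \cong \mbb{P}^1$, and $\E$ is a smooth projective surface with a zero section. The singular fibers lie over a nonempty finite set $\Delta_0$, and each of them is a reduced cycle of $N$ smooth rational curves. Denote the generic fiber by $E$.

Fix $b_0 \in \Delta_0$ and a uniformizer $t$ at $b_0$. Let $\Theta_i$, $i \in \Z / N\Z$, be the components of the fiber over $b_0$, in cyclic order, with $\Theta_0$ meeting the zero section. Let $o_i := \Theta_i \cap \Theta_{i+1}$.

Suppose $L$ is a field containing $\k(B_0)$. A real valuation $\nu$ of $L$ is called {\em normalized} if $\nu \geq 0$ on $\mcal{O}_{B_0, b_0}$ and $\nu(t) = 1$. Given such $\nu$, each point $\phi \in E(L)$ has a reduction in the fiber over $b_0$. Define $u_{\nu}(\phi) \in \R / N\Z$ as follows. If the reduction lies on $\Theta_i$ and is not a node, then $u_{\nu}(\phi) := i$. If the reduction is $o_i$, then
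\begin{equation} \label{eqn1.1}
u_{\nu}(\phi) := i + \nu(\phi^* x) ,
\end{equation}
where $x$ is a local equation of $\Theta_{i+1}$ at $o_i$. In this case $0 < \nu(\phi^* x) < 1$, because $t / x$ is a local equation of $\Theta_i$.

\begin{lem} \label{lem1.1}
The map $u_{\nu} : E(L) \to \R / N\Z$ is a group homomorphism.
\end{lem}

\begin{proof}
This is Tate's uniformization (\cite{DR} Chapter VII, \cite{Mu}). Over $\k((t))$ one has $E = \mbb{G}_{\mrm{m}} / q^{\Z}$ with $q$ of order $N$. If $z$ is the coordinate of $\mbb{G}_{\mrm{m}}$, the completion of $\E$ along the fiber is the quotient by $q^{\Z}$ of the infinite chain whose $i$th chart has coordinates $z / t^i$ and $t^{i+1} / z$. Hence, up to a sign depending on the direction of the numbering, $u_{\nu}$ is the map induced by $\nu$ on $E(\widehat{L}) = \widehat{L}^{\times} / q^{\Z}$.
\end{proof}

Put $m := n - 1 \geq 2$, and let $\E^m$ be the $m$th fiber power over $B_0$. Fix a local equation $x$ of $\Theta_1$ at $o_0$, and write $x_i$ for its pullback from the $i$th factor. For $2 \leq j \leq m$ let $\xi_j \in \E^m$ be the generic point of $\{o_0\}^j \times \Theta_0^{m-j}$, and let
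\[ T_j := \opn{Spec} \k[t, x_1, y_1, \ldots, x_j, y_j] / (x_1 y_1 - t, \ldots, x_j y_j - t) . \]
This is the toric variety of the cone over the cube $[0,1]^j$. A monomial $\chi = t^{c_0} x_1^{c_1} \cdots x_j^{c_j}$, with $c_i \in \Z$, corresponds to the affine function
\[ h_{\chi}(u) := c_0 + c_1 u_1 + \cdots + c_j u_j . \]
A Zariski neighborhood of $\xi_j$ in $\E^m$ maps smoothly to $T_j$, and there the closure of $\xi_j$ is the preimage of the origin.

There are similar charts at all points of the singular fibers, and the components of these fibers are smooth. So $\E^m$, with the singular fibers as boundary, is a toroidal embedding without self-intersection. By \cite{KKMS} Chapter II, Theorem 11*, it has a projective toroidal resolution
\[ Y \to \E^m . \]
We fix one. It is an isomorphism over $B_0 - \Delta_0$. Near $\xi_j$ it is the pullback of a toric resolution $\widetilde{T}_j \to T_j$, which is given by a triangulation of $[0,1]^j$ with rational vertices. In particular the fiber of $Y$ over $\xi_j$ is the fiber of $\widetilde{T}_j$ over the origin, with scalars extended to $\k(\xi_j)$.

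Since $j \geq 2$ the cube is not a simplex. So we can choose a $(j-1)$-simplex $\sigma_j$ of the triangulation whose relative interior $\sigma_j^{\circ}$ lies in $(0,1)^j$. The corresponding orbit lies over the origin. It is $\opn{Spec} \k[\chi_j^{\pm 1}]$, where $\chi_j$ is a monomial such that $h_{\chi_j} = 0$ is the hyperplane spanned by $\sigma_j$. Define
\[ P_j \subset Y \]
to be the closure of $\opn{Spec} \k(\xi_j)[\chi_j^{\pm 1}]$. It is a subvariety of the fiber over $b_0$, of dimension $m - j + 1$. Also choose an $m$-simplex in the triangulation of $[0,1]^m$, and let $p \in Y$ be the corresponding closed point over $\xi_m$.

\begin{exa}
$T_2$ is the three dimensional ordinary double point. Cutting the square along the diagonal $u_1 = u_2$ gives a small resolution. Then $\sigma_2$ is the diagonal, $\chi_2 = x_1 / x_2$, and for $m = 2$ the subvariety $P_2$ is the exceptional line.
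\end{exa}

We shall need many copies of the fiber over $b_0$. Let $B = \mbb{P}^1 \to B_0$ be a finite morphism that is \'etale over $\Delta_0$. There are such morphisms of arbitrarily large degree: take a coordinate on $B_0$ with no zero or pole in $\Delta_0$, and extract a root of order invertible in $\k$. The variety $Y_B := Y \times_{B_0} B$ is smooth, being \'etale over $Y$ near the singular fibers and smooth over $B$ elsewhere. At each point $b \in B$ above $b_0$ it has the same toric description as $Y$. We write $\xi_{j,b}$, $P_{j,b}$ and $p_b$ for the copies of $\xi_j$, $P_j$ and $p$ over $b$.

\begin{lem} \label{lem1.2}
Let $Z \subset Y_B$ be a subvariety dominating $B$. Let $\nu$ be a normalized valuation of $\k(Z)$ whose center on $\E^m \times_{B_0} B$ is $\xi_{j,b}$, and write $u := (\nu(x_1), \ldots, \nu(x_j))$.
\begin{enumerate}
\rmitem{1} If $u \in \sigma_j^{\circ}$, and the residue of $\chi_j$ is transcendental over $\k(\xi_{j,b})$, then $Z$ contains $P_{j,b}$.
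\rmitem{2} There is a nonempty open set $W_{\mu} \subset (0,1)^m$, depending only on $Y$, $p$ and $\mu$, such that if $j = m$ and $u \in W_{\mu}$, then $Z$ contains the $\mu$th infinitesimal neighborhood of $p_b$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The center of $\nu$ on $Y_B$ is a point of $Z$. Since $u \in \sigma_j^{\circ}$, this point belongs to $\opn{Spec} \k(\xi_{j,b})[\chi_j^{\pm 1}]$. By the assumption on the residue it is the generic point.

\medskip \noindent
(2) The toric chart at $p_b$ gives independent monomials $z_0, \ldots, z_m$ that form a regular system of parameters. Put $l_i := h_{z_i}$. The interior of the chosen $m$-simplex is the set where all $l_i$ are positive, and at one of its points they are all equal. Let $W_{\mu}$ be the subset of this interior on which $l_i < 2 l_{i'}$ for all $i, i'$, and on which the numbers $\sum \alpha_i l_i$, for $\alpha \in \mbb{N}^{m+1}$ with $|\alpha| \leq 2\mu$, are distinct. The second condition removes finitely many hyperplanes, so $W_{\mu}$ is open and nonempty.

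Suppose $u \in W_{\mu}$. Then the center of $\nu$ is $p_b$. Let $\psi$ be an element of the local ring at $p_b$ that is not in $\mfrak{m}^{\mu + 1}$. Write $\psi = \psi_0 + \psi_1$, where $\psi_0 \in \k[z_0, \ldots, z_m]$ has degree at most $2\mu$, and $\psi_1 \in \mfrak{m}^{2\mu + 1}$. The monomials of $\psi_0$ have distinct values, and one of them has degree at most $\mu$. So with $l := \min_i l_i(u)$ we get
\[ \nu(\psi_0|_Z) \leq 2 \mu l < (2\mu + 1) l \leq \nu(\psi_1|_Z) . \]
Hence $\psi|_Z \neq 0$. This shows that the ideal of $Z$ is contained in $\mfrak{m}^{\mu + 1}$.
\end{proof}


\section{Degenerating Curves}

In this section we produce the valuations required by Lemma \ref{lem1.2}, starting from an inequality between degrees.

Let $R$ be a discrete valuation ring, essentially of finite type over $\k$, which dominates $\mcal{O}_{B_0, b_0}$ and has $t$ as a uniformizer. Denote its fraction field by $K$ and its residue field by $\kappa$. Let $L$ be a finitely generated extension of $K$ of transcendence degree $1$, and let $C$ be the regular projective curve over $K$ with function field $L$. A point $\phi \in E(L)$ is a morphism $C \to E_K$. Its degree, which is $0$ if $\phi$ is not dominant, equals $\deg_K \phi^* \mcal{O}(0)$. By the theorem of the cube, $\deg$ is a quadratic form on $E(L)$.

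Since $R$ is excellent, $C$ has a regular projective model $S$ over $R$, whose special fiber $\sum n_v F_v$ has regular components crossing normally. We can also arrange that finitely many given points of $E(L)$ extend to morphisms $S \to \E_R$. See \cite{Lp} and \cite{Liu} Section 9.2.

Let $\Gamma$ be the dual graph of the special fiber. An edge $e$ from $v$ to $v'$ is a point of $F_v \cap F_{v'}$. We give it the weight and the length
\[ w_e := [\kappa(e) : \kappa] , \qquad \ell_e := 1 / (n_v n_{v'}) . \]
Let $z, z'$ be local equations of $F_v, F_{v'}$ at $e$. The point of the edge at distance $\tau$ from $v$ is identified with the monomial valuation $\nu$ such that $\nu(z) = 1/n_v - n_{v'} \tau$ and $\nu(z') = n_v \tau$. In this way the points of $\Gamma$ become normalized valuations of $L$ extending that of $K$. If $\psi$ is a unit times $z^a z'^{a'}$, then
\begin{equation} \label{eqn2.1}
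\nu(\psi) = a / n_v + (n_v a' - n_{v'} a) \, \tau .
\end{equation}
Note that the slope here is the order at $e$ of the function $(\psi^{n_v} / t^a)|_{F_v}$.

The next lemma is a version of the slope formula and its consequences (cf.\ \cite{BPR}). We include a proof, since our special fibers need not be reduced and $\kappa$ need not be perfect.

\begin{lem} \label{lem2.1}
Suppose $\phi \in E(L)$ extends to a morphism $S \to \E_R$.
\begin{enumerate}
\rmitem{1} The map $\Gamma \to \R / N\Z$, $\nu \mapsto u_{\nu}(\phi)$, is continuous. On each oriented edge $e$ it is affine, with an integer slope $s_{\phi}(e)$.
\rmitem{2} For each vertex $v$ one has $\sum w_e s_{\phi}(e) = 0$, the sum being over the edges at $v$, oriented away from $v$.
\rmitem{3} Summing over all edges, $\sum_e w_e \ell_e s_{\phi}(e)^2 = N \deg \phi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\phi(e)$ is not a node, the map is constant on the closed edge $e$. If $\phi(e) = o_i$, it is given on the closed edge by (\ref{eqn1.1}). The function $\phi^* x$ divides $t$ at $e$, so it is a unit times a monomial, and (\ref{eqn2.1}) applies. In both cases the edge is mapped into one of the intervals $[i, i+1]$.

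\medskip \noindent
(2) If $\phi(F_v)$ is a point other than a node, all slopes at $v$ vanish.

Suppose $\phi(F_v)$ is a node. Then $\psi := \phi^* x$ divides $t$ along all of $F_v$. Let $a$ be its order along $F_v$. The function $(\psi^{n_v} / t^a)|_{F_v}$ has zeros and poles only at double points of the fiber. The sum in question is the degree of its divisor, which is $0$.

Finally suppose $F_v$ maps onto $\Theta_i \otimes \kappa$, with degree $d_v$. Every point $e$ of $F_v$ over $o_i$ is a double point, because $\phi^* x$ vanishes at $e$, divides $t$, and is not identically zero on $F_v$. By (\ref{eqn2.1}) with $a = 0$, the slope is $n_v$ times the ramification index of $\phi|_{F_v}$ at $e$. So these edges contribute $n_v d_v$. By symmetry the edges over $o_{i-1}$ contribute $-n_v d_v$. The remaining slopes vanish.

\medskip \noindent
(3) Let $c \in \R / N\Z$ be different from the values at the vertices. Define the flux through $c$ to be $\sum w_e |s_{\phi}(e)|$, summing over the edges whose image contains $c$. By (2) it does not depend on $c$.

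Take $c$ slightly larger than $0$. The edges that count are those going upwards from a vertex with value $0$. By the proof of (2) the flux is $\sum n_v d_v$, summed over the components $F_v$ that map onto $\Theta_0 \otimes \kappa$. This sum is $\deg \phi$. Indeed, if $\phi$ is dominant then $n_v$ and $d_v$ are the ramification indices and residue degrees over the generic point of $\Theta_0 \otimes \kappa$; and otherwise the sum is empty.

Now integrate the flux over $\R / N\Z$. The image of $e$ has length $\ell_e |s_{\phi}(e)|$, and the formula follows.
\end{proof}

Fix once and for all real numbers $\lambda_1 = 1, \lambda_2, \ldots, \lambda_m$ that are linearly independent over $\mbb{Q}$. We extend $\deg$ to a quadratic form on $E(L) \otimes \R$. Given $\phi_1, \ldots, \phi_j \in E(L)$ that reduce to $o_0$, we write $x_i$ for $\phi_i^* x$, so that monomials become elements of $L$.

\begin{thm} \label{thm2.1}
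Let $2 \leq j \leq m$, let $W \subset (0,1)^j$ be open, and let $\chi$ be a monomial such that $h_{\chi}$ is nonconstant and has a zero in $W$. There is a number $\epsilon > 0$, depending only on $N$, $W$, $\chi$ and the $\lambda_i$, with the following property. Suppose $\phi_1, \ldots, \phi_j \in E(L)$ satisfy
\begin{equation} \label{eqn2.2}
\sum_{i=2}^j \deg(\phi_i - \lambda_i \phi_1) < \epsilon^2 \deg \phi_1 .
\end{equation}
Then the valuation of $K$ extends to a normalized valuation $\nu$ of $L$ such that every $\phi_i$ reduces to $o_0$, the point $u = (\nu(x_1), \ldots, \nu(x_j))$ lies in $W$, $h_{\chi}(u) = 0$, and the residue of $\chi$ is transcendental over $\kappa$.
\end{thm}

The point is that $\epsilon$ is independent of $R$, of the curve $C$, and of the degrees of the $\phi_i$.

\begin{proof}
Write $\lambda := (\lambda_1, \ldots, \lambda_j)$ and $h := h_{\chi}$. There are three steps.

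\medskip \noindent
Step 1. We choose $\epsilon$. Let $a \in W$ be a zero of $h$. The linear part of $h$ is nonzero and has integer coefficients, so it does not vanish on $\lambda$. Replacing $\chi$ by $\chi^{-1}$ if necessary, assume it is positive on $\lambda$. Choose $\theta, \delta > 0$ such that:
\begin{enumerate}
\rmitem{a} the $2\delta$-neighborhood of the segment from $a - \theta\lambda$ to $a + \theta\lambda$ is in $W$;
\rmitem{b} $h < 0$ within distance $2\delta$ of $a - \theta\lambda$, and $h > 0$ within distance $2\delta$ of $a + \theta\lambda$.
\end{enumerate}
By Kronecker's theorem every ray of direction $\lambda$ is dense in $\R^j / N\Z^j$. As the torus is compact, there is a time $I_0$ such that every such ray comes within distance $\delta$ of $a - \theta\lambda$ by time $I_0$. Put
\[ I := I_0 + 2\theta , \qquad \epsilon := \delta / I . \]

\medskip \noindent
Step 2. We find a path in $\Gamma$ whose image is almost straight. Choose $S$ so that all $\phi_i$ and all $\phi_i + \phi_{i'}$ extend to it. The $\phi_i$ give a map $\mathbf{u} : \Gamma \to \R^j / N\Z^j$, with slope vectors $s(e) = (s_1(e), \ldots, s_j(e))$. Slopes are additive in $\phi$ by Lemma \ref{lem1.1}. So by Lemma \ref{lem2.1}(3) and polarization,
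\[ \sum_e w_e \ell_e \Bigl( \sum_i c_i s_i(e) \Bigr)^2 = N \deg \Bigl( \sum_i c_i \phi_i \Bigr) \]
for all real $c_i$. Let $\rho(e)$ be the Euclidean norm of $s(e) - s_1(e) \lambda$. Then (\ref{eqn2.2}) says that $\sum w_e \ell_e \rho(e)^2 < \epsilon^2 \sum w_e \ell_e s_1(e)^2$. The Cauchy--Schwarz inequality gives
\begin{equation} \label{eqn2.3}
\sum_e w_e |s_1(e)| \cdot \ell_e \rho(e) \ < \ \epsilon \sum_e w_e |s_1(e)| \cdot \ell_e |s_1(e)| .
\end{equation}

Discard the edges with $s_1(e) = 0$, and orient the others so that $s_1(e) > 0$. By Lemma \ref{lem2.1}(2) the positive integers $w_e s_1(e)$ form a flow without sources or sinks. Hence there is a finite list of directed cycles in which each edge $e$ occurs exactly $w_e s_1(e)$ times. By (\ref{eqn2.3}) one of these cycles, say $\gamma$, satisfies
\[ \sum_{e \in \gamma} \ell_e \rho(e) < \epsilon \sum_{e \in \gamma} \ell_e s_1(e) . \]

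Travel periodically around $\gamma$, spending time $\ell_e s_1(e)$ on the edge $e$. Apply $\mathbf{u}$, and lift to a path $c : \R \to \R^j$. While on $e$ we have $\| c' - \lambda \| = \rho(e) / s_1(e)$. So the periodic function $\| c' - \lambda \|$ has mean value less than $\epsilon$. Its integral over some interval of length $I$ is therefore less than $\epsilon I = \delta$. After shifting the time we get
\begin{equation} \label{eqn2.4}
\| c(\tau) - c(0) - \tau\lambda \| < \delta \quad \text{for } 0 \leq \tau \leq I .
\end{equation}

\medskip \noindent
Step 3. We cross the hyperplane. Changing the lift by an element of $N\Z^j$, we may assume that $c(0) + \tau_1 \lambda$ is within $\delta$ of $a - \theta\lambda$ for some $0 \leq \tau_1 \leq I_0$. By (\ref{eqn2.4}), (a) and (b), during the time $[\tau_1, \tau_1 + 2\theta]$ the path $c$ stays in $W$, and passes from $h < 0$ to $h > 0$.

Let $\nu \in \Gamma$ be our position at the last moment in this interval when $h = 0$. Since $W \subset (0,1)^j$, all $\phi_i$ reduce to $o_0$ at $\nu$, and the position of $c$ is $u = (\nu(x_1), \ldots, \nu(x_j))$. So $u \in W$ and $h(u) = 0$.

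The point $\nu$ is followed by a piece of an edge $e$ that maps into $W$, and on which $h$ has positive slope. In particular $\phi_i(e) = o_0$ for all $i$, so near $e$ the function $\chi$ is a unit times a monomial in $z, z'$. By (\ref{eqn2.1}), $\nu$ is at a rational distance from the ends of the edge. Blowing up double points only subdivides $\Gamma$, and any rational point becomes a vertex after finitely many such steps. So we may assume that $\nu$ is the initial vertex $v$ of $e$. Now $\chi$ has order $0$ along $F_v$, and (\ref{eqn2.1}) shows that $\chi|_{F_v}$ vanishes at $e$. A nonzero function on $F_v$ that has a zero is transcendental over $\kappa$.
\end{proof}


\section{The Gluing}

We now arrange that, given any $r$ horizontal subvarieties, inequality (\ref{eqn2.2}) holds for all of them at one and the same singular fiber.

Let $2 \leq d \leq n - 1$, and put
\[ j := m - d + 2 . \]
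Then $2 \leq j \leq m$ and $\dim P_j = d - 1$. Choose an open set $W \subset (0,1)^j$ whose intersection with the hyperplane $h_{\chi_j} = 0$ is a nonempty subset of $\sigma_j^{\circ}$. Let $\epsilon_d$ be the number that Theorem \ref{thm2.1} provides for $(W, \chi_j)$. When $d = 2$ we decrease $\epsilon_2$, so that it also serves for the set $W_{\mu}$ of Lemma \ref{lem1.2} and some monomial whose hyperplane meets $W_{\mu}$. These numbers do not depend on the cover $B \to B_0$, which has not been chosen yet.

Let $\mcal{D}_d$ be the set of nonzero, nonnegative real polynomials $D(a_1, \ldots, a_{d-1})$ on $(\R^m)^{d-1}$ that are quadratic forms in each vector variable $a_i$. For $D \in \mcal{D}_d$ and a real $m \times m$ matrix $g$ with rows $g_1, \ldots, g_m$, define
\[ \Phi(D, g) := \epsilon_d^2 \, D(g_1, g_{j+1}, \ldots, g_m) - \sum_{i=2}^j D(g_i - \lambda_i g_1, g_{j+1}, \ldots, g_m) . \]
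This is linear in $D$ and homogeneous in $g$.

The following fact is closely related to Davenport's approximation of lattice bases (\cite{Ca} Chapter I).

\begin{lem}[Approximation] \label{lem3.1}
Every singular real $m \times m$ matrix is a limit of positive multiples of elements of $\opn{GL}_m(\Z)$.
\end{lem}

\begin{proof}
A singular matrix $M$ factors through $\R^{m-1}$. Approximating the two factors by rational matrices, and clearing denominators, we may assume $M$ is integral. By the Smith normal form and a permutation of columns, $M = U J V$ with $U, V \in \opn{GL}_m(\Z)$ and $J$ strictly upper triangular. For every positive integer $i$ the matrix $U (1 + iJ) V$ is in $\opn{GL}_m(\Z)$, and $i^{-1} U (1 + iJ) V$ tends to $M$.
\end{proof}

\begin{lem} \label{lem3.2}
There is a finite set $G_d \subset \opn{GL}_m(\Z)$ such that for any $D_1, \ldots, D_r \in \mcal{D}_d$, some $g \in G_d$ satisfies $\Phi(D_i, g) > 0$ for all $i$.
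\end{lem}

\begin{proof}
Given $D_1, \ldots, D_r$, choose $a = (a_1, \ldots, a_{d-1})$ at which none of them vanishes. Let $M$ be the matrix with rows
\[ \lambda_1 a_1, \ \ldots, \ \lambda_j a_1, \ a_2, \ \ldots, \ a_{d-1} . \]
It is singular, as $j \geq 2$, and $\Phi(D_i, M) = \epsilon_d^2 D_i(a) > 0$. By Lemma \ref{lem3.1} there is $g \in \opn{GL}_m(\Z)$ with $\Phi(D_i, g) > 0$ for all $i$. For fixed $g$ this is an open condition on $(D_1, \ldots, D_r)$. We may scale each $D_i$ to have norm $1$, and such $r$-tuples form a compact set. So finitely many $g$ suffice.
\end{proof}

We can now define $X$. Choose the cover $B \to B_0$ of degree at least the cardinality of $G := G_2 \cup \cdots \cup G_{n-1}$. Let $\Delta \subset B$ be the preimage of $\Delta_0$. Assign a matrix $g(b) \in \opn{GL}_m(\Z)$ to each $b \in \Delta$, in such a way that every element of $G$ is assigned to some point above $b_0$.

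Let $A$ be the part of $Y_B$ over $B - \Delta$. It is the $m$th power of an elliptic curve over $B - \Delta$, so $\opn{GL}_m(\Z)$ acts on it. For $b \in \Delta$ let $Y^b$ be the part of $Y_B$ over $(B - \Delta) \cup \{b\}$. Define $X$ by gluing the varieties $Y^b$ along the open immersions
\begin{equation} \label{eqn3.1}
A \xrightarrow{\ g(b) \ } A \subset Y^b .
\end{equation}
There is a morphism $f : X \to B = \mbb{P}^1$, and over $(B - \Delta) \cup \{b\}$ it is the projection of $Y^b$. Properness is local on the base, so $f$ is proper. Thus $X$ is a smooth complete variety of dimension $n$, and the generic fiber of $f$ is $E^m$ over $\k(B)$. We regard $P_{j,b}$ and $p_b$ as lying in $X$, by means of the chart $Y^b$.

\begin{thm} \label{thm3.1}
Let $Z_1, \ldots, Z_r \subset X$ be horizontal subvarieties of dimension $d$, where $2 \leq d \leq n - 1$. There is a point $b$ above $b_0$ such that every $Z_i$ contains the $(d-1)$-dimensional subvariety $P_{j,b}$. If $d = 2$, every $Z_i$ also contains the $\mu$th infinitesimal neighborhood of $p_b$.
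\end{thm}

\begin{proof}
We first attach a polynomial to a horizontal subvariety $Z$ of dimension $d$. Let $Z_{\eta} \subset E^m$ be its generic fiber, in the coordinates of $A$. It has dimension $d - 1$ over $\k(B)$. A vector $a \in \Z^m$ is a homomorphism $E^m \to E$. Define
\[ D_Z(a_1, \ldots, a_{d-1}) := \bigl( a_1^* \mcal{O}(0) \cdots a_{d-1}^* \mcal{O}(0) \cdot Z_{\eta} \bigr) . \]
By the projection formula this is the degree of $(a_1, \ldots, a_{d-1}) : Z_{\eta} \to E^{d-1}$, taken to be $0$ if the map is not dominant. By the theorem of the cube it is a quadratic form in each $a_i$, so it extends to a real polynomial. This polynomial is nonnegative on integer vectors, hence everywhere. It is nonzero, because some projection of $Z_{\eta}$ to $d - 1$ of the factors is dominant. Therefore $D_Z \in \mcal{D}_d$.

By Lemma \ref{lem3.2} there is a point $b$ above $b_0$ such that $g := g(b)$ satisfies $\Phi(D_{Z_i}, g) > 0$ for all $i$. Let $Z$ be one of the $Z_i$, and put $L := \k(Z)$. By (\ref{eqn3.1}), in the chart $Y^b$ the generic point of $Z$ is $(\phi_1, \ldots, \phi_m) \in E(L)^m$, where $\phi_i$ is the restriction to $Z_{\eta}$ of the row $g_i$.

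Since $\Phi(D_Z, g) > 0$ we have $D_Z(g_1, g_{j+1}, \ldots, g_m) > 0$. So the map
\[ (\phi_{j+1}, \ldots, \phi_m) : Z_{\eta} \to E^{m-j} \]
is dominant. Let $K$ be the function field of the target. As $m - j = d - 2$, the extension $L / K$ has transcendence degree $1$. Let $R$ be the local ring of $\E^{m-j} \times_{B_0} B$ at the generic point of $\Theta_0^{m-j}$ in the fiber over $b$. (For $j = m$ this is $\mcal{O}_{B,b}$.) The projection to $B$ is smooth at that point. So $R$ is a discrete valuation ring with uniformizer $t$, fraction field $K$ and residue field $\k(\xi_{j,b})$.

We are now in the situation of Section 2. For integers $c_1, \ldots, c_j$, and hence for real numbers, the degree over $K$ is given by
\[ \deg \Bigl( \sum_{i=1}^j c_i \phi_i \Bigr) = D_Z \Bigl( \sum_{i=1}^j c_i g_i, \, g_{j+1}, \ldots, g_m \Bigr) . \]
So $\Phi(D_Z, g) > 0$ is precisely inequality (\ref{eqn2.2}) with $\epsilon = \epsilon_d$. Theorem \ref{thm2.1}, applied to $(W, \chi_j)$, gives a valuation centered at $\xi_{j,b}$ that satisfies the hypotheses of Lemma \ref{lem1.2}(1). Hence $P_{j,b} \subset Z$. If $d = 2$ we apply Theorem \ref{thm2.1} once more, to the set $W_{\mu}$, and use Lemma \ref{lem1.2}(2).
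\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm0.1}}]
A horizontal subvariety contains horizontal subvarieties of all smaller positive dimensions, namely closures of subvarieties of its generic fiber. So for part (1) we may assume that all $Z_i$ have dimension $d$, and also that $d < n$. For part (2) we may assume they are surfaces. Now use Theorem \ref{thm3.1}.
\end{proof}

\begin{exa}
Assume $r \geq 2$. Let $Q \in E$ be a nonzero $N$-torsion point. The closures of $E \times 0 \times \cdots \times 0$ and $E \times Q \times 0 \times \cdots \times 0$ are disjoint surfaces in the projective variety $Y_B$. In $X$ they have a curve in common. By contrast, the zero section and the section $(Q, 0, \ldots, 0)$ are disjoint smooth curves in $X$, because $\opn{GL}_m(\Z)$ permutes the $N$-torsion sections. So Theorem \ref{thm0.1} does not hold for $d = 1$.
\end{exa}


\section{Cycles, Currents and Adeles}

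Let $X$ be as in Theorem \ref{thm0.1}, with $r \geq 2$. A class $H$ as in the introduction exists: take the closure of an ample divisor on the generic fiber. Write $[X_b]$ for the class of a fiber of $f$.

\begin{lem} \label{lem4.1}
Let $d \geq 1$. A cycle with rational coefficients that is numerically equivalent to a nonzero multiple of $H^{n-d}$ has a horizontal component.
\end{lem}

\begin{proof}
The class $[X_b] \cdot H^{d-1}$ has degree $0$ on every $d$-dimensional subvariety of a fiber. Its degree on $H^{n-d}$ is the degree of $H^{n-1}$ on the generic fiber, which is positive.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm0.2}}]
(1) Say $d \leq d'$. By Lemma \ref{lem4.1} and Theorem \ref{thm0.1}(1), the supports of the two cycles meet in dimension at least $d - 1 \geq 1$. On the other hand $d + d' - n \leq d - 2$.

\medskip \noindent
(2) If $d + d' \geq n$ and $d, d' \leq n - 2$, then $d, d' \geq 2$, and part (1) gives a counterexample. If one of the dimensions is $n$ there is nothing to prove.

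It remains to treat a divisor class $\alpha$ and an arbitrary class $\beta$ on a smooth complete variety $V$. Here the argument is standard. Choose a dense open set $U \subset V$ on which the line bundle of $\alpha$ is trivial. By Chow's lemma and resolution of singularities there is a birational morphism $\pi : V' \to V$ with $V'$ smooth and projective. By the moving lemma on $V'$, the class $\pi^* \beta$ has a representative all of whose components meet $\pi^{-1}(U)$. Hence $\beta = \pi_* \pi^* \beta$ has a representative all of whose components meet $U$. This cycle meets properly any representative of $\alpha$ supported on $V - U$.
\end{proof}

\begin{exa}
Products of three classes already cause trouble in dimension $3$. Take $n = r = 3$. By Lemma \ref{lem4.1} and Theorem \ref{thm0.1}(1), any three divisors in the class $H$, effective or not, have supports with a common curve. So $H^3$ cannot be computed from a proper intersection of three divisors in this class.
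\end{exa}

\begin{proof}[Proof of Corollary \textup{\ref{cor0.1}}]
By Theorem \ref{thm0.1}(2), a horizontal subvariety of dimension $d \geq 2$ has a point where its Zariski tangent space has dimension $n$. If $d < n$ this point is singular. Now apply Lemma \ref{lem4.1}.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor0.2}}]
Since $X$ is smooth, $\mcal{F}^{\bdot}_X$ is a flasque resolution of $\Omega^{\bdot}_{X/\k}[2n]$; see \cite{Ye} Corollary 0.3 and its proof. Consider one of the cocycles. Let $-i$ be its degree and $T$ its support. Its class in $\mrm{H}^{2n-i}_{\mrm{DR}}(X)$ vanishes on $X - T$. So the restriction of this class to a smooth fiber $X_b$ comes from
\[ \mrm{H}^{2n-i}_{T_b}(X_b, \Omega^{\bdot}_{X_b/\k}) = \mrm{H}^{\mrm{DR}}_{i-2}(T_b) , \]
where $T_b := T \cap X_b$. This group is zero if $i - 2 > 2 \dim T_b$, by \cite{Ha1} Chapter II. As $i \geq 2d - 1$, we get $\dim T_b \geq d - 1$ for infinitely many $b$. Therefore $T$ has a horizontal component of dimension at least $d$, and Theorem \ref{thm0.1}(1) applies.
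\end{proof}

\begin{rem}
The action of adeles is not affected by any of this. Denote by $\mcal{F}^{p,q}_X$ and $\mcal{A}^{p,q}_X$ the bigraded pieces, as in \cite{Ye}. A section of $\mcal{F}^{-d,-d}_X$ is supported in dimension at most $d$, and an adelic form in $\mcal{A}^{c,c}_X$ carries it into $\mcal{F}^{c-d,c-d}_X$. So the product always has support of at most the expected dimension, wherever the current lies. Corollary \ref{cor0.2} shows that this cannot in general be achieved by replacing the form with a current of the same class and intersecting supports.
\end{rem}

\begin{rem}
Assume $\opn{char} \k = 0$. By the effacement theorem of Bloch--Ogus and Gabber (\cite{BO}, \cite{CHK}), a de Rham class supported on a proper closed subset of a smooth variety vanishes on a neighborhood of any finite set contained in an affine open set. The finite set $\{ p_b \} \subset X$ meets every horizontal surface. So by the proof of Corollary \ref{cor0.2}, none of the classes $H, H^2, \ldots, H^{n-2}$ vanishes on an open set containing it.
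\end{rem}

\begin{que}
The proof of Theorem \ref{thm2.1} uses the compactness of the real torus attached to a degenerating abelian variety. Does $(\mrm{M}_{d,d'})$ hold on every smooth complete toric variety?
\end{que}


\end{document}
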